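\documentclass[10pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hl}{h_{lin}}

\begin{document}

\title{Linear entropy and the existence of differentiable models for $\Z^{k}$ actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which free $\Z^{k}$ actions, on a finite or infinite measure space, are isomorphic to an action by $C^{1}$ diffeomorphisms of a compact manifold with an invariant Borel measure. They are exactly those for which an entropy invariant, normalized by the side of a cube rather than its volume, is finite. Equivalently, they are those with a Lipschitz model of finite box dimension. The result fails for $C^{2}$ diffeomorphisms, and the invariant cannot be replaced by slow entropy.
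\end{abstract}
\maketitle

\section{Introduction}

Let $T=(T^{u})_{u\in\Z^{k}}$ be a free action on a Lebesgue space $(\Omega,\mathcal{B},\mu)$. We are mainly interested in finite-measure preserving (f.m.p.) and infinite-measure preserving (i.m.p.) actions, but assume only that $\mu$ is $\sigma$-finite and quasi-invariant. A \emph{differentiable model} of $T$ is an action by $C^{1}$ diffeomorphisms of a compact manifold, together with a Borel measure which makes it isomorphic to $T$. As in \cite{KT,Ho}, this measure need not be absolutely continuous, nor locally finite.

For ergodic $\Z$-actions the existence of such models was settled by the generator theorems of Krieger \cite{Kri} and Krengel \cite{Kre}, which place every f.m.p. action of finite entropy, and every conservative i.m.p. action, inside a horseshoe. For $k\geq2$ the general results have been negative. Katok and Thouvenot \cite{KT} introduced slow entropy and used it to find f.m.p. $\Z^{2}$-actions which have zero entropy in every direction and no differentiable model. Hochman \cite{Ho} developed a slow entropy $\rho_{slow}$ for i.m.p. actions and found obstructions there as well; see \cite{KKW} for a survey. Both arguments use only that a diffeomorphism is a Lipschitz map of a space of finite box dimension. In the other direction, as pointed out in \cite{Ho}, sufficient conditions have been lacking. Our main result is a condition which is both necessary and sufficient.

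\begin{thm}\label{thm:main}
For a free $\Z^{k}$-action $T$ the following are equivalent.
\begin{enumerate}
\item $T$ has a differentiable model.
\item $T$ is isomorphic to an action by Lipschitz homeomorphisms of a compact metric space of finite upper box dimension, with a Borel measure.
\item The linear entropy $\hl(T)$ is finite.
\end{enumerate}
When they hold, there is a differentiable model on a torus whose dimension depends only on $k$, and it is the restriction of a $C^{1}$ action of $\R^{k}$.
\end{thm}

The invariant is defined as follows. Write $|\cdot|$ for the maximum norm on $\R^{k}$ and $Q_{n}=\{u\in\Z^{k}:|u|\leq n\}$. For a finite partition $\mathcal{P}$ let $\mathcal{P}^{Q_{n}}=\bigvee_{u\in Q_{n}}T^{u}\mathcal{P}$.

\begin{defn}
$\hl(T,\mathcal{P})$ is the infimum of the $h>0$ for which there are families $W_{n}$, each of at most $e^{hn}$ atoms of $\mathcal{P}^{Q_{n}}$, such that a.e. point lies in a member of $W_{n}$ for all large $n$. The \emph{linear entropy} of $T$ is
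\[
\hl(T)=\inf\,\sup_{j}\hl(T,\mathcal{P}_{j}),
\]
where the infimum is over refining sequences $(\mathcal{P}_{j})$ of finite partitions whose translates generate $\mathcal{B}$.
\end{defn}

This depends only on the measure class, which is why one criterion covers finite and infinite measures. It is often easy to verify. For example, it holds for every free action on a subshift with $e^{O(n)}$ patterns on $Q_{n}$, such as the space-time diagrams of a one-dimensional cellular automaton. Thus Ledrappier's three-dot system \cite{Le} is realized by two commuting $C^{1}$ diffeomorphisms of a torus.

Neither the invariant nor the degree of smoothness can be replaced by the natural alternatives.

\begin{thm}\label{thm:examples}
There exist free ergodic $\Z^{2}$-actions of each of the following kinds.
\begin{enumerate}
\item[(a)] A f.m.p. action with a differentiable model but no $C^{2}$ model.
\item[(b)] A f.m.p. action with no differentiable model, for which the Hamming covering numbers of the $Q_{n}$-names of every finite partition are $O(n^{2})$. In particular $\rho_{slow}=0$.
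\item[(c)] An i.m.p. action with a differentiable model and $\rho_{slow}=2$.
\end{enumerate}
\end{thm}

Part (c) answers in the negative the question, left open in \cite{Ho}, of whether $\rho_{slow}>1$ is by itself an obstruction for i.m.p. actions.

The substance of Theorem \ref{thm:main} is the implication (3)$\Rightarrow$(1). The difficulty is that the diffeomorphisms must commute on the whole manifold, and not only on the set which carries the measure. In Section \ref{sec:coding} we code $T$, up to a time change, by a hierarchy of cubes in $\R^{k}$. A cube of side $L$ carries one of $e^{O(L)}$ labels, and this label determines those of the cubes below it. In Section \ref{sec:realization} we realize every such hierarchy by a $C^{1}$ limit of conjugates of a fixed action, so that commutation is automatic. The label of a cube of side $L$ is stored as a displacement of size $e^{-O(L)}$. When an orbit enters the cube, the label is computed from that of a larger cube, written at a much finer scale, and then magnified by shears which look small in a suitable moving frame. Displacements lie on long helices. This makes each conjugacy almost linear on the region where much finer ones act, so finitely many coordinates can be reused indefinitely.

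Several ingredients have well-known ancestors. Approximation by conjugation is due to Anosov and Katok \cite{AK}. The frames are built like Millionshchikov's cocycles \cite{Mi}, and their use across scales is related to the $C^{1}$ perturbations of \cite{Bo,BCS}. The helices exploit the phenomenon behind Whitney's arc of critical points \cite{Wh}. The solenoid is realized by nested periodic balls, as in \cite{BF}, and the time change is in the spirit of Rudolph \cite{Ru}. We make no claim about absolutely continuous invariant measures, and have not tried to economize on the dimension.

\section{Linear entropy and hierarchical coding}\label{sec:coding}

Fix a probability measure $\nu$ equivalent to $\mu$. We discard invariant null sets without comment.

\subsection{Lipschitz actions}

The implication (1)$\Rightarrow$(2) is clear, and (2)$\Rightarrow$(3) is a pointwise form of the argument of \cite{KT}.

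\begin{lem}
Suppose $(\Omega,d)$ is compact, has upper box dimension $\delta<\infty$, and each $T^{u}$ is $K^{|u|}$-Lipschitz, $K>1$. Then $\hl(T)\leq\delta\log K$.
\end{lem}

\begin{proof}
Call $x$ \emph{$n$-safe} for the ball $B(z,r)$ if $|d(T^{u}x,z)-r|>n^{-k-2}$ for all $u\in Q_{n}$. Given $x,z$, the set of $r$ for which this fails has length $O(n^{-2})$. By Borel--Cantelli and Fubini, for a.e. $r$, a.e. $x$ is $n$-safe for all large $n$. Choose a sequence of such balls which separates points, and let $\mathcal{P}_{j}$ be generated by the first $j$ of them. Two points which are $n$-safe for these balls, and within $n^{-k-2}K^{-n}$ of each other, lie in the same atom of $\mathcal{P}_{j}^{Q_{n}}$. So at most $K^{(\delta+o(1))n}$ atoms contain such a point.
\end{proof}

\subsection{Hierarchical systems}

Throughout Sections \ref{sec:coding} and \ref{sec:realization},
\[
M=10^{k+10},\qquad L_{n}=M^{n}.
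\]
A \emph{cube of level $n$} is a set $I=t_{I}+[-L_{n}/2,L_{n}/2)^{k}$ with $t_{I}\in\frac{1}{2}L_{n}\Z^{k}$. Its \emph{class} is $t_{I}/L_{n}\bmod\Z^{k}$. There are $2^{k}$ classes, and the cubes of a given level and class tile $\R^{k}$. The \emph{core} of $I$ is $t_{I}+(-3L_{n}/8,3L_{n}/8)^{k}$. Its \emph{parent} $I^{+}$ is the cube of level $n+1$ for which
\[
t_{I}-t_{I^{+}}\in D_{n+1}:=\tfrac{1}{2}L_{n}\Z^{k}\cap[-L_{n+1}/4,L_{n+1}/4)^{k}.
\]
The closure of $I$ lies in the core of $I^{+}$. For each level fix a smooth partition of unity $\phi_{I}(t)=\phi((t-t_{I})/L_{n})$, with $\phi$ independent of $n$ and $\phi_{I}$ compactly supported in the core of $I$.

Let $\Sigma=\varprojlim\R^{k}/L_{n}\Z^{k}$. The level $n$ cubes \emph{of a point} $b\in\Sigma$ are the translates $I-t$, where $t$ represents $b$ modulo $L_{n+1}\Z^{k}$. They inherit centers, classes, cores, parents and functions $\phi_{I}$.

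\begin{defn}
A \emph{hierarchical system} of rate $h\geq1$, starting at $n_{0}$, consists of:
\begin{itemize}
\item sets $\mathcal{A}_{n}$ with $|\mathcal{A}_{n}|\leq e^{hL_{n}}$ for $n\geq n_{0}$, and maps $f_{n,v}:\mathcal{A}_{n}\to\mathcal{A}_{n-1}$ for $n>n_{0}$, $v\in D_{n}$;
\item integers $m_{j}$ and \emph{special levels} $n_{j}=\lfloor hL_{m_{j}}/\log10\rfloor$, $j\geq1$, with $m_{1}\geq n_{0}$ and $m_{j+1}\geq n_{j}+20$;
\item maps $g_{j}:\mathcal{A}_{n_{j}}\to\{0,\ldots,L_{j}-1\}^{k}$.
\end{itemize}
A \emph{configuration} $\omega$ is a point $b\in\Sigma$ with a label $r_{I}\in\mathcal{A}_{n}$ on each of its cubes of level $n\geq n_{0}$, such that $r_{I}=f_{n+1,t_{I}-t_{I^{+}}}(r_{I^{+}})$.
\end{defn}

Note that $L_{j}^{k}\leq m_{j}$ when $n_{0}$ is large. The group $\R^{k}$ acts freely on the space $X$ of configurations: $S^{t}$ adds $t$ to $b$ and moves the labeled cubes by $-t$. Put
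\[
\psi_{j}(\omega)=\sum_{I\text{ of level }n_{j}}\phi_{I}(0)\,g_{j}(r_{I})\in\R^{k}.
\]
The following is proved in Section \ref{sec:realization}.

\begin{thm}\label{thm:hier}
There is a torus $\mathbb{T}$, depending only on $k$, with the following property. Let $h\geq1$ and let $n_{0}$ be large enough in terms of $k,h$. For every hierarchical system of rate $h$ starting at $n_{0}$, there are a $C^{1}$ action $\Phi$ of $\R^{k}$ on $\mathbb{T}$, a $C^{1}$ cocycle $\alpha:\R^{k}\times\mathbb{T}\to\R^{k}$ with $\|\partial_{t}\alpha\|\leq1/2$, and a Borel injection $\iota:X\to\mathbb{T}$, such that
\begin{equation}\label{eq:hier}
\iota(S^{t}\omega)=\Phi^{t}\iota(\omega),\qquad\alpha(t,\iota(\omega))=\sum_{j}\bigl(\psi_{j}(S^{t}\omega)-\psi_{j}(\omega)\bigr).
\end{equation}
\end{thm}

In the rest of this section we assume $\hl(T)<\infty$ and deduce Theorem \ref{thm:main}.

\subsection{Phases of low complexity}

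Take a generating refining sequence with $\hl(T,\mathcal{P}_{j})<h_{0}$ for all $j$, and put $\xi_{L}=\mathcal{P}_{j(L)}^{Q_{L}}$, where $j(L)\nearrow\infty$. If $j(L)$ grows slowly enough then, by Borel--Cantelli, there are families $W_{L}$ of at most $e^{h_{0}L}$ atoms of $\xi_{L}$ such that $\xi_{L}(x)\in W_{L}$ for a.e. $x$ and all large $L$. Write $x\sim_{L}y$ if $\xi_{L}(x)=\xi_{L}(y)$. The partitions $\xi_{L}$ increase and separate points, and
\begin{equation}\label{eq:filt}
x\sim_{L}y\quad\Longrightarrow\quad T^{u}x\sim_{L-|u|}T^{u}y.
\end{equation}

We need to draw approximate grids on orbits. An arbitrary Rokhlin tower will not do, since its names may be too complex at intermediate scales. For $G\geq2$ let $\mathcal{F}_{G}$ be the translation invariant family of maps $\Z^{k}\to\Z^{k}/G\Z^{k}$ of the form
\[
u\mapsto u+b_{0}+\sum_{i=1}^{k}\lfloor l_{i}(u)\rfloor b_{i},
\]
with $b_{i}\in\Z^{k}$ and $l_{i}$ real affine functions. They have at most $(GL)^{C}$ restrictions to $Q_{L}$, where $C=C(k)$. Indeed, the coefficients of $l_{i}$ may be taken in $[0,G)^{k+1}$, and the values $\lfloor l_{i}(u)\rfloor$ are then determined by their position relative to $O(GL^{k+1})$ hyperplanes.

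\begin{lem}\label{lem:phase}
Let $G,D\geq2$ and $\varepsilon>0$. For all large $R$, writing $\tilde{R}=\lfloor R/\log^{2}R\rfloor$, there is a $\xi_{R}$-measurable $\vartheta:\Omega\to\Z^{k}/G\Z^{k}$ such that, for $x$ outside a set of $\nu$-measure at most $\varepsilon$,
\begin{enumerate}
\item[(i)] $\vartheta(T^{u}x)=\vartheta(x)+u$ for $u\in Q_{D}$;
\item[(ii)] $u\mapsto\vartheta(T^{u}x)$ agrees on $Q_{\tilde{R}}$ with a member of $\mathcal{F}_{G}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a=\lfloor R/10k\rfloor$ and $R'=\lfloor R/2\rfloor$. For an atom $A$ of $\xi_{R'}$ let $\Lambda_{A}$ be the group generated by the $u\in Q_{a}$ with $A\cap T^{u}A\neq\emptyset$. By \eqref{eq:filt}, $T^{u}y\sim_{R'-a}y$ for each such $u$ and all $y\in A$. By the Steinitz lemma \cite{GS}, vectors in $Q_{a}$ with sum zero can be ordered so that all partial sums lie in $Q_{ka}$. So any $v\in\Lambda_{A}\cap Q_{a}$ is a sum of generators with partial sums in $Q_{2ka}$. It follows that
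\[
T^{v}x\sim_{R'-(2k+2)a}x\qquad\text{whenever }T^{Q_{a}}x\text{ meets }A.
\]
The index tends to infinity with $R$, and the action is free. Hence, for any fixed $D'$, with probability tending to $1$ none of the groups $\Lambda_{A}$ with $A$ meeting $T^{Q_{a}}x$ has a non-zero vector in $Q_{D'}$.

Choose for each $\Lambda_{A}$ a basis $(b_{i})$ with $\prod|b_{i}|$ at most $C(k)$ times its covolume in its span \cite{LLL}. There are then linear functionals $l_{i}$ on $\R^{k}$, dual to this basis, with $\|l_{i}\|\leq C/|b_{i}|$.

We now use min-wise hashing \cite{Br}. Choose independently and uniformly an ordering of the atoms of $\xi_{R'}$, a vector $c\in[0,1]^{k}$, and $r\in\{\tilde{R},3\tilde{R},\ldots,(2N-1)\tilde{R}\}$, where $N=\lfloor a/4\tilde{R}\rfloor$. Given $x$, let $A$ be the least atom met by $T^{Q_{r}}x$, say $T^{w}x\in A$ with $w\in Q_{r}$, and set
\[
\vartheta(x)=-w+\sum_{i}\lfloor l_{i}(w)+c_{i}\rfloor b_{i}\pmod G.
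\]
Two choices of $w$ differ by an element of $\Lambda_{A}$, and so give the same value. Thus $\vartheta$ is well defined and $\xi_{R}$-measurable.

Let $P(r)$ be the number of atoms met by $T^{Q_{r}}x$. The least atom met by $T^{Q_{r+\tilde{R}}}x$ is also met by $T^{Q_{r-\tilde{R}}}x$, except with probability
\[
\frac{1}{N}\sum_{r}\Bigl(1-\frac{P(r-\tilde{R})}{P(r+\tilde{R})}\Bigr)\leq\frac{1}{N}\sum_{r}\log\frac{P(r+\tilde{R})}{P(r-\tilde{R})}\leq\frac{\log|Q_{a}|}{N}\longrightarrow0.
\]
In that event we can take $w\in Q_{r-\tilde{R}}$, and for $u\in Q_{\tilde{R}}$ the value $\vartheta(T^{u}x)$ is computed from the same $A$, with $w-u$ in place of $w$. This gives (ii). If also $|b_{i}|>D'$ for all $i$, then the integer parts are constant for $u\in Q_{D}$, except with probability $O(D/D')$. This gives (i). Take $D'$ and then $R$ large, and apply Fubini.
\end{proof}

\subsection{The coding}

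Let $h=4h_{0}+1$ and let $n_{0}$ be large. Put $m_{1}=n_{0}$. Given $m_{j}$, and hence $n_{j}$, apply Lemma \ref{lem:phase} with $G=L_{j}$, $D=2L_{n_{j}}$ and $\varepsilon=2^{-j}$, obtaining $\vartheta_{j}$ and $R_{j}$ with $\tilde{R}_{j}\geq4L_{n_{j}}$. Then choose $m_{j+1}\geq n_{j}+20$ so large that $L_{n_{j+1}}\geq R_{j}$. Almost every $x$ satisfies (i) and (ii) for all large $j$.

If $n=n_{j}$ is special, let $s_{n}(x)\in\{0,\ldots,L_{j}-1\}^{k}$ represent $-\vartheta_{j}(x)$. Otherwise let $s_{n}=0$. Say that $x$ is \emph{$n$-good} if
\begin{itemize}
\item $x\sim_{2L_{n}}T^{u}y$ for some $u\in Q_{2L_{n}}$ and some $y$ with $\xi_{4L_{n}}(y)\in W_{4L_{n}}$; and
\item whenever $n_{j}\leq n$ and $4L_{n}\leq\tilde{R}_{j}$, the map $u\mapsto\vartheta_{j}(T^{u}x)$ agrees on $Q_{L_{n}}$ with a member of $\mathcal{F}_{L_{j}}$.
\end{itemize}
Define $a_{n}(x)=*$ if $x$ is not $n$-good, and otherwise
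\[
a_{n}(x)=\Bigl(\xi_{2L_{n}}(x),\ s_{n}(x),\ \bigl(a_{n-1}(T^{v+s_{n}(x)}x)\bigr)_{v\in D_{n}}\Bigr),
\]
omitting the last entry when $n=n_{0}$. Let $\mathcal{A}_{n}$ consist of $*$ and the values of $a_{n}$. Let $f_{n,v}$ extract the entry indexed by $v$, and let $g_{j}$ extract $s_{n_{j}}$, with $f_{n,v}(*)=*$ and $g_{j}(*)=0$.

\begin{lem}
This is a hierarchical system of rate $h$.
\end{lem}

\begin{proof}
For $n$-good $x$ there are, by \eqref{eq:filt}, at most $|Q_{2L_{n}}|e^{4h_{0}L_{n}}$ possibilities for $\xi_{2L_{n}}(x)$. Unwinding the recursion leads only to points $T^{u}x$ with $|u|\leq L_{n}/3$. So $a_{n}(x)$ is determined by $\xi_{2L_{n}}(x)$ and the values $\vartheta_{j}(T^{u}x)$ with $u\in Q_{L_{n}}$ and $n_{j}\leq n$. If $R_{j}\leq L_{n}$, these values are themselves determined by $\xi_{2L_{n}}(x)$. This leaves at most one $j$, the one with $n_{j}\leq n<n_{j+1}$.

If $4L_{n}\leq\tilde{R}_{j}$, goodness leaves at most $L_{n}^{C}$ possibilities for the values of $\vartheta_{j}$. If $\tilde{R}_{j}/4<L_{n}<R_{j}$, let $n'\geq n_{j}$ be the largest level with $4L_{n'}\leq\tilde{R}_{j}$. Above level $n'$ the recursion does not involve $\vartheta_{j}$. It reaches $(L_{n}/L_{n'})^{k}\leq C\log^{2k}L_{n}$ points at level $n'$. For each of them it suffices to know whether it is $n'$-good and, if so, which of at most $L_{n}^{C}$ patterns of $\vartheta_{j}$ surrounds it. In all cases
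\[
|\mathcal{A}_{n}|\leq1+|Q_{2L_{n}}|\exp\bigl(4h_{0}L_{n}+C\log^{2k+1}L_{n}\bigr)\leq e^{hL_{n}}.\qedhere
\]
\end{proof}

Let $\delta_{j}(x)\in\{0,\ldots,L_{j}-1\}^{k}$ represent $\vartheta_{j+1}(x)-\vartheta_{j}(x)$ modulo $L_{j}$. By (i), only finitely many terms are non-zero in
\[
c(u,x)=\sum_{j}\bigl(\delta_{j}(x)-\delta_{j}(T^{u}x)\bigr).
\]

\begin{prop}\label{prop:coding}
There is a measurable map $\omega:\Omega\to X$ such that
\begin{enumerate}
\item[(a)] $\omega(T^{u}x)=S^{u+c(u,x)}\omega(x)$;
\item[(b)] for each $t$, $\psi_{j}(S^{t}\omega(x))=\delta_{j}(x)$ for all large $j$;
\item[(c)] if $\omega(x)$ and $\omega(x')$ are in the same $S$-orbit, then $x$ and $x'$ are in the same $T$-orbit.
\end{enumerate}
\end{prop}

\begin{proof}
Put $o_{j}=o_{j}(x)=-\sum_{i\leq j}\delta_{i}(x)$, so $o_{0}=0$ and $|o_{j}|\leq2L_{j}$. The congruences $b\equiv\vartheta_{j}(x)+o_{j-1}\pmod{L_{j}}$ are compatible, and define a point $b=b(x)\in\Sigma$ whose cubes have integer centers. For a cube $I$ of $b$ of level $n$, put
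\[
x_{I}=T^{t_{I}+o_{j}}x,\qquad\text{where }j\geq1\text{ is least with }n\leq n_{j}.
\]
Call $I$ \emph{central} if $|t_{I}|\leq L_{n}$. Parents of central cubes are central, as are all high enough ancestors of any cube. If $I$ is central and $n$ is large, then $|t_{I}+o_{j}|\leq2L_{n}$, so $x_{I}$ is $n$-good by (ii) and the choice of the families $W_{L}$. If moreover $n=n_{j}$, then by (i),
\[
s_{n}(x_{I})\equiv-\vartheta_{j}(x)-t_{I}-o_{j}\equiv-\vartheta_{j}(x)+b-o_{j}\equiv\delta_{j}(x)\pmod{L_{j}},
\]
and so $s_{n}(x_{I})=\delta_{j}(x)=o_{j-1}-o_{j}$. Therefore, special or not, $x_{J}=T^{t_{J}-t_{I}+s_{n}(x_{I})}x_{I}$ whenever $J^{+}=I$. This says that the labels $r_{I}=a_{n}(x_{I})$ on central cubes of high level are consistent. They extend downwards to a unique configuration $\omega(x)$, which satisfies (b).

Let $x'=T^{u}x$ and $c=c(u,x)$. For large $j$ we have $o_{j}(x')=o_{j}(x)+c$, so $b(x')=b(x)+u+c$. The cubes move by $-u-c$, and the points $x_{I}$ of high level do not change. This gives (a).

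Finally let $\omega(x')=S^{t}\omega(x)$. Then $t\in\Z^{k}$, and by (b) the difference $o_{j}(x')-o_{j}(x)$ is eventually a constant $c$. Comparing the first entries of the labels of a high cube containing the origin, and using \eqref{eq:filt}, we get $T^{c-t}x'\sim_{L_{n}}x$ for all large $n$. Hence $T^{c-t}x'=x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Apply Theorem \ref{thm:hier} to the system above. For each $y\in\mathbb{T}$ the map $t\mapsto t+\alpha(t,y)$ is a diffeomorphism of $\R^{k}$. By the cocycle identity and the implicit function theorem, the formula
\[
\Psi^{t+\alpha(t,y)}y=\Phi^{t}y
\]
defines a $C^{1}$ action $\Psi$ of $\R^{k}$. It has the same orbits as $\Phi$ and is free on $\iota(X)$. By Proposition \ref{prop:coding}(b), the sum $\beta(x)=\sum_{j}(\psi_{j}(\omega(x))-\delta_{j}(x))$ has finitely many non-zero terms. For $t=u+c(u,x)$, equation \eqref{eq:hier} and Proposition \ref{prop:coding}(a) give
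\[
t+\alpha(t,\iota\omega(x))=u+\beta(T^{u}x)-\beta(x).
\]
Hence $\pi(x)=\Psi^{-\beta(x)}\iota\omega(x)$ satisfies $\pi T^{u}=\Psi^{u}\pi$. If $\pi(x)=\pi(x')$, then $x'=T^{u}x$ for some $u$ by Proposition \ref{prop:coding}(c), and $u=0$ by freeness of $\Psi$ on $\iota(X)$. So $\pi$ is an equivariant Borel injection, and $(\Psi^{u})_{u\in\Z^{k}}$ with the measure $\pi\mu$ is the desired model.\qed

\section{Realization of hierarchical systems}\label{sec:realization}

We now prove Theorem \ref{thm:hier}. Constants $C$ depend only on $k$ and $h$. Fix a smooth $\kappa:\R\to[0,1]$ with $|\kappa'|\leq2$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The solenoid}

\begin{lem}\label{lem:clock}
There are a torus $B$ with commuting $C^{1}$ vector fields $\partial_{1},\ldots,\partial_{k}$, invariant open sets $B_{0}\supset B_{1}\supset\cdots$, and smooth maps $\theta_{n}:B_{n}\to\R^{k}/L_{n}\Z^{k}$ and $\zeta_{n}:B\to[0,1]$, such that:
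\begin{enumerate}
\item[(a)] $\theta_{n}$ is locally a coordinate projection plus a constant, and carries $\partial_{i}$ to $\partial/\partial t_{i}$. The maps $\theta_{n}$ are compatible and identify $\bigcap B_{n}$ with $\Sigma$.
\item[(b)] $\zeta_{n}$ is compactly supported in $B_{n}$ and equals $1$ on $B_{n+1}$. Also $\partial_{i}\zeta_{n}=0$ and $\|D\zeta_{n}\|\leq C10^{n}$.
\end{enumerate}
\end{lem}

\begin{proof}
By taking products it suffices to construct one vector field. In $\mathbb{C}^{M}$ let $R=\diag(2\pi ij/M)_{j=1}^{M}$ and $e=M^{-1/2}(1,\ldots,1)$. The vectors $\exp(aR)e$, $a\in\Z/M\Z$, are orthonormal. Put
\[
c_{n}(t)=\sum_{j=1}^{n}10^{-j}\exp(tR/L_{j-1})e,\qquad B_{n}=\{(t\bmod1,v):t\in\R,\ |v-c_{n}(t)|<10^{-n}/2\}.
\]
For fixed $t$, the ball of index $n+1$ lies within $0.15\cdot10^{-n}$ of $c_{n}(t)$. If $t-t'$ is a multiple of $L_{j-1}$ but not of $L_{j}$, then $|c_{j}(t)-c_{j}(t')|=\sqrt{2}\,10^{-j}$. So $\theta_{n}=t\bmod L_{n}$ is well defined on $B_{n}$. Writing $c_{n}$ for $c_{n}\circ\theta_{n}$, let $\zeta_{n}=\kappa(5\cdot10^{n}|v-c_{n}|)$, and consider
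\[
\dot{t}=1,\qquad\dot{v}=\zeta_{0}Rv+\sum_{n\geq1}(L_{n}^{-1}-L_{n-1}^{-1})\zeta_{n}R(v-c_{n}).
\]
The $n$-th term has $C^{1}$ norm $O(L_{n-1}^{-1})$. Since $\dot{c}_{n+1}-\dot{c}_{n}=L_{n}^{-1}R(c_{n+1}-c_{n})$, induction shows that on $B_{n}$ the terms of index less than $n$ add up to $\dot{c}_{n}+L_{n-1}^{-1}R(v-c_{n})$. As $R$ is skew-Hermitian, $|v-c_{n}|$ is conserved on $B_{n}\setminus B_{n+1}$. Thus $B_{n}$ and $\zeta_{n}$ are invariant. Finally $\dot{v}=0$ for $|v|\geq1$, so $\mathbb{C}^{M}$ may be replaced by a torus.
\end{proof}

From now on $\partial$ is any one of the $\partial_{i}$. An $L_{n}\Z^{k}$-periodic function of $t\in\R^{k}$ is regarded as a function on $B_{n}$.

\subsection{Frames}

Let $\Delta=\diag(1,-1)$. By a \emph{loop} we mean a smooth map $G:\R\to SL_{2}(\R)$ which has some $L_{n}$ as a period. Its \emph{velocity} is $G'G^{-1}$. Homotopies of loops are smooth and have a common period.

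\begin{lem}\label{lem:loops}
Let $\Lambda_{*}>0$ and $\Lambda_{q}=(1+2^{-q})\Lambda_{*}$. There are smooth families of loops $G_{q}(\cdot,\xi)$, $|\xi|\leq\Lambda_{q}$, with $G_{0}=\mathrm{Id}$ and period independent of $\xi$, such that
\[
A_{q}(t,\xi)=\partial_{t}G_{q}\,G_{q}^{-1}+\xi\,G_{q}\Delta G_{q}^{-1}
\]
satisfies $\|A_{q}(t,\xi)-A_{q}(t,0)\|\leq2^{1-q}\Lambda_{*}$. Moreover $G_{q}(\cdot,0)$ is homotopic to $G_{q+1}(\cdot,0)$ through loops whose velocity is within $2^{2-q}\Lambda_{*}$ of $A_{q}(\cdot,0)$.
\end{lem}

\begin{proof}
Suppose $G_{q}$ is given. If $\bar{Z}$ is smooth and $1$-periodic with $|\bar{Z}'|\leq\Lambda_{q}$, and $Z(t)=\ell\bar{Z}(t/\ell)$ with $\ell$ a large power of $M$, then
\begin{equation}\label{eq:GZ}
G_{q}[Z](t):=G_{q}(t,Z'(t))e^{Z(t)\Delta}\quad\text{is a loop with velocity}\quad A_{q}(t,Z'(t))+O(1/\ell).
\end{equation}
Choose $\bar{Z}$ with $\bar{Z}(1/4)=-\bar{Z}(3/4)>\Lambda_{q+1}/4$. Let $\varphi_{1},\varphi_{2}$ rise smoothly from $0$ to $1$ in small intervals around $1/4$ and $3/4$ respectively, on which $|\bar{Z}|>\Lambda_{q+1}/4+\delta$ for some $\delta>0$. For $|\xi|\leq\Lambda_{q+1}$ put $\eta=2\sinh(\xi\ell/2)$, and for $0\leq t\leq\ell$ put
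\[
S(t)=\begin{pmatrix}1&\eta\varphi_{2}(t/\ell)\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\eta\varphi_{1}(t/\ell)&1\end{pmatrix}O_{\xi},\qquad O_{\xi}=\frac{1}{\sqrt{1+e^{\xi\ell}}}\begin{pmatrix}e^{\xi\ell/2}&-1\\1&e^{\xi\ell/2}\end{pmatrix}.
\]
A computation gives $S(\ell)=O_{\xi}e^{\xi\ell\Delta}$. So $G_{q+1}(t,\xi)=G_{q}[Z](t)S(t)e^{-\xi t\Delta}$ extends smoothly with period $\ell$, and $A_{q+1}(\cdot,\xi)$ is the velocity of $G_{q}[Z]S$. Since $|\eta|\leq e^{\Lambda_{q+1}\ell/2}$, we have $e^{Z\Delta}S'S^{-1}e^{-Z\Delta}=O(e^{-2\delta\ell})$. Thus $A_{q+1}(\cdot,\xi)$ is within $O(e^{-2\delta\ell})$ of the velocity of $G_{q}[Z]$, which does not depend on $\xi$. Take $\ell$ large. For the homotopy use $G_{q}[\tau Z]$, $0\leq\tau\leq1$, and then multiply on the right by a path of constant matrices from $\mathrm{Id}$ to $O_{0}$.
\end{proof}

Put $p=2k$ and $\Lambda=60hM$. Let $\mathbb{E}$ be the tensor product of $kp$ copies of $\R^{2}$, indexed by $(i,r)\in\{1,\ldots,k\}\times\Z/p\Z$, with its standard orthonormal basis. Let $e_{r}$ be the basis vector which has $(1,0)$ in the factors $(i,r)$, $1\leq i\leq k$, and $(0,1)$ in the others. Let $E_{r}$ map $e_{r-1}$ to $e_{r}$ and annihilate all other basis vectors. The next lemma provides \emph{frames} $N_{q}$ in which each of these shears is very small on a grid of walls.

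\begin{lem}\label{lem:frames}
There are maps $N_{\sigma}:\R^{k}\to GL(\mathbb{E})$, jointly smooth in $\sigma\geq0$ and $t$, with $N_{0}=\mathrm{Id}$, and powers $\ell_{q}\geq M$ of $M$, such that for each integer $q\geq1$:
\begin{enumerate}
\item[(a)] for $q-1\leq\sigma\leq q$, $N_{\sigma}$ is $\ell_{q}\Z^{k}$-periodic and $\|\partial N_{\sigma}N_{\sigma}^{-1}-\partial N_{q-1}N_{q-1}^{-1}\|\leq C2^{-q}$;
\item[(b)] $\|N_{q}E_{r}N_{q}^{-1}\|\leq2^{-q}e^{-\Lambda\ell_{q}}$ on the set $\mathcal{W}_{q,r}$ of points having some coordinate within distance $1$ of $\ell_{q}(r/p+\Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth $1$-periodic $\varphi$ with $\varphi'\geq-1$ and $\varphi(1/p)-\varphi(0)\geq3/4-1/p$. Apply Lemma \ref{lem:loops} with $\Lambda_{*}=4\Lambda\|\varphi'\|_{\infty}$. For large $\ell=\ell_{q}$ set
\[
Z_{r}(t)=4\Lambda\ell\,\varphi(t/\ell-r/p),\qquad N_{q}(t)=\bigotimes_{(i,r)}G_{q}[Z_{r}](t_{i}).
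\]
Join each factor to $G_{q}(\cdot,0)$ by the loops $G_{q}[\tau Z_{r}]$, and join $G_{q-1}(\cdot,0)$ to $G_{q}(\cdot,0)$ as in Lemma \ref{lem:loops}. Concatenating these homotopies smoothly and using \eqref{eq:GZ} gives (a).

Now $N_{q}$ is a matrix which is bounded, together with its inverse, independently of $\ell$, times a diagonal matrix. Conjugation by the latter multiplies $E_{r}$ by $\exp(2\sum_{i}(Z_{r}-Z_{r-1})(t_{i}))$. Each summand is at most $4\Lambda\ell/p$, and on $\mathcal{W}_{q,r}$ one of them is at most $4\Lambda\ell(1/p-3/4)+C$. So the factor is at most $Ce^{-2\Lambda\ell}$, and (b) follows for large $\ell$.
\end{proof}

Let $V=\R^{3}\otimes\mathbb{E}$, on which $N_{\sigma}$ acts through the second factor. We write $y^{r}\in\R^{3}$ for the coefficient of $e_{r}$ in $y\in V$. To pass from one frame to the next, put
\[
\Theta_{q}(t,\eta,y)=N_{q-1}(t)^{-1}N_{\sigma}(t)y,\qquad\sigma=q-1+\eta\,\tau_{q}(|y|),\quad0\leq\eta\leq1.
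\]
Here $\tau_{q}$ is smooth with values in $[0,1]$, equals $1$ near $0$ and $0$ on $[1,\infty)$, and $\delta=\sup|r\tau_{q}'(r)|$ is small. Then $D_{y}\Theta_{q}$ differs from $N_{q-1}^{-1}N_{\sigma}$ by $O_{q}(\delta)$, and the same holds for their $t$-derivatives. For small $\delta$, $\Theta_{q}(t,\eta,\cdot)$ is therefore a local diffeomorphism which is the identity outside the unit ball, hence a diffeomorphism. Also, by Lemma \ref{lem:frames}(a), $w=\partial\Theta_{q}\circ\Theta_{q}^{-1}$ satisfies
\begin{equation}\label{eq:framecost}
\|N_{q-1}\,D_{y}w\,N_{q-1}^{-1}\|\leq C2^{-q}.
\end{equation}
Fix such a $\tau_{q}$. Let $K_{q}$ be an increasing sequence which bounds $e^{\Lambda\ell_{q}}$, the $C^{2}$ norms of $N_{q}^{\pm1}$, the first and second derivatives of $\Theta_{q}^{\pm1}$, and the reciprocal of the length of an initial interval on which $\tau_{q}=1$. All of this depends only on $k$ and $h$. We take $n_{0}\geq K_{1}+10$.

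\subsection{Layout of the conjugacies}

Put
\[
\rho_{n}=e^{-hL_{n}},\qquad\text{so that}\qquad\rho_{n+1}=\rho_{n}^{M}.
\]
Let $\mathbb{V}$ be the sum of $21\cdot2^{k}$ copies of $V$, called \emph{blocks}. They are indexed by pairs $c=(i,s)$, where $i\in(\Z/20\Z)\cup\{*\}$ and $s$ is a class. We work on $B\times\mathbb{V}\times\R^{k}$, with coordinates $(b,y,z)$, $y=(y_{c})$. The last coordinate will record the cocycle.

The conjugacies are products of smooth diffeomorphisms called \emph{gates}. Each gate changes only one block, or only $z$, and has a \emph{span} $[m,n]$. We call $n$ its \emph{level}. There are four kinds.
\begin{itemize}
\item For each $n\geq n_{0}$ and class $s$, a \emph{memory gate} on block $(n\bmod20,s)$, with span $[n,n]$. It writes the labels of level $n$.
\item For each $j$ and class $s$, a \emph{display gate} on block $(*,s)$, with span $[m_{j},n_{j}]$. It writes the values of $g_{j}$, at a much coarser scale.
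\item For each $j$, an \emph{output gate} on $z$, with span $[m_{j},n_{j}-1]$. It adds $\psi_{j}$ to $z$.
\item \emph{Frame gates}, each of which raises the index of the frame of a block by one.
\end{itemize}
Memory and display gates are both called \emph{amplifiers}. To place the frame gates, start each block with frame $N_{0}$ and go through its amplifiers by increasing level. If the current frame is $N_{q-1}$, the next amplifier has span $[m,n]$, and $K_{q}\leq m-10$, insert a frame gate with span $[m-10,m-10]$, after which the frame is $N_{q}$. So every amplifier has a frame $N_{q}$ with $q\geq1$ and $K_{q}\leq m$, and $q\to\infty$ with the level.

The spans of two gates on the same block are at distance at least $10$. At most $2^{k+3}$ gates have a given $m$, or a given $n$. Every span satisfies
\begin{equation}\label{eq:span}
10^{n}\leq\rho_{m}^{-1},\qquad\text{and moreover}\qquad L_{n_{j}}^{-1}\leq\rho_{m_{j}}^{10}.
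\end{equation}
When discussing a gate of level $n$ we write $F\lesssim F'$ for $F\leq n^{C}F'$. By \eqref{eq:span}, the factor $n^{C}$ is less than any prescribed negative power of $\rho_{m}$ once $n_{0}$ is large.

A gate with span $[m,n]$ on block $c$ will be the identity where $|y_{c}|\geq\rho_{m}$. Let $r_{i,c}$ be the largest such $\rho_{m}$ among the gates on block $c$ of level at least $i$, and define
\[
\chi_{i}(y)=\prod_{c}\kappa\Bigl(\frac{|y_{c}|-r_{i,c}}{\rho_{i}}\Bigr).
\]
Then $\|D\chi_{i}\|\leq C/\rho_{i}$, $\chi_{i}=1$ near $\supp\chi_{i+1}$, and
\begin{equation}\label{eq:chi}
\chi_{i}\text{ is invariant under all gates of level at least }i.
\end{equation}
A gate with span $[m,n]$ will be cut off by $\zeta_{n+1}(b)\chi_{m-3}(y)$. Otherwise it will depend on $b$ only through $t=\theta_{n+1}(b)$.

\subsection{The gates}

The frame gate of level $n$ on block $c$ which introduces $N_{q}$ is
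\[
y_{c}\mapsto\rho_{n}\Theta_{q}(t,\zeta_{n+1}\chi_{n-3},y_{c}/\rho_{n}).
\]
This is a diffeomorphism, because $\chi_{n-3}$ does not depend on $y_{c}$ for $|y_{c}|\leq\rho_{n}$.

The other gates store numbers on the helices
\[
\gamma_{m}(u)=\rho_{m}^{3}\bigl(u,e^{iu/\rho_{m}^{7}}\bigr)\in\R\times\mathbb{C}=\R^{3},\qquad0\leq u\leq1.
\]
Fix a real $\varphi\in C_{c}^{\infty}(\mathbb{C})$ equal to $\arg$ near $1$, and define $\pi_{m}:\R^{3}\to\R$ by
\[
\pi_{m}\bigl(\rho_{m}^{3}(u,v)\bigr)=u+\rho_{m}^{7}\,\varphi\bigl(ve^{-iu/\rho_{m}^{7}}\bigr).
\]
Then $\pi_{m}\gamma_{m}(u)=u$, $\|D\pi_{m}\|\leq C\rho_{m}^{-3}$ and $\|D^{2}\pi_{m}\|\leq C\rho_{m}^{-13}$. Let $\beta_{m}:\R^{3}\to[0,1]$ be smooth, equal to $1$ within $\rho_{m}^{12}$ of the helix and supported within $\rho_{m}^{11}$ of it, with $\|D\beta_{m}\|\leq\rho_{m}^{-12}$. Near $\supp\beta_{m}$ the function $\pi_{m}$ is a branch of $\rho_{m}^{7}\arg v$. This gives the key property of the helix:
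\begin{equation}\label{eq:flat}
\|D\pi_{m}\|\leq C\rho_{m}^{4}\quad\text{on }\supp\beta_{m}.
\end{equation}

Identify $\mathcal{A}_{n}$ with a $\rho_{n}$-separated subset of $[0,1]$, and encode $\{0,\ldots,L_{j}-1\}^{k}$ by a $1/m_{j}$-separated subset of $[0,1]$. We always extend a function on a $\delta$-separated set smoothly to $\R$, with values in the convex hull of its range, constant within $\delta/3$ of each point of the set, and with $i$-th derivative at most $C\delta^{-i}$ times its maximum, $i=1,2$. Let $\bar{g}_{j}:\R\to\R^{k}$ be the extended decoding map. The $j$-th output gate is
\[
z\mapsto z+\zeta_{n_{j}}\chi_{m_{j}-3}\sum_{I\text{ of level }n_{j}}\phi_{I}(t)\,\bar{g}_{j}\bigl(\pi_{m_{j}}(y^{0}_{(*,s(I))})\bigr),
\]
where $s(I)$ is the class of $I$. We say that it \emph{reads} $y^{0}_{(*,s(I))}$ when $t$ is in the core of $I$.

It remains to define the amplifier with span $[m,n]$, class $s$, block $c$ and frame $N_{q}$. Let $\lambda=e^{\Lambda\ell_{q}}$, so $\lambda\leq m$. Let $P$ be the least multiple of $p$ with $\lambda^{P}\geq\rho_{n+1}^{-7}$. Put $v_{0}=a_{0}e_{0}$ and $v_{i}=(\mathrm{Id}+\lambda E_{i})v_{i-1}$, let $a_{i}$ be the coefficient of $e_{i}$ in $v_{i}$, and choose $a_{0}$ so that $a_{P}=1$. Since $a_{i}\geq\lambda a_{i-1}$, we have $a_{0}\leq\rho_{n+1}^{7}$, and all coefficients of $v_{0},\ldots,v_{P}$ are in $[0,1]$.

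We define the gate for $t$ in a cube $I$ of level $n$ and class $s$. There it \emph{reads} the coordinate
\[
y'=y^{0}_{(n+1\bmod20,\ s(I^{+}))}.
\]
Let $f_{I}:\mathcal{A}_{n+1}\to[0,1]$ be $f_{n+1,t_{I}-t_{I^{+}}}$ for a memory gate, and the code of $g_{j}\circ f_{n+1,t_{I}-t_{I^{+}}}$ for a display gate. Extend it to $\R$ and put $F_{I}=\gamma_{m}\circ f_{I}\circ\pi_{n+1}$. Then $|F_{I}|\leq2\rho_{m}^{3}$. Since $|\gamma_{m}'|\leq2\rho_{m}^{-4}$, the bounds on $\pi_{n+1}$ give
\begin{equation}\label{eq:F}
\|DF_{I}\|\leq\rho_{n+1}^{-5},\qquad\|D^{2}F_{I}\|\leq\rho_{n+1}^{-15},\qquad\|DF_{I}\|\leq\rho_{n+1}^{2}\ \text{ on }\supp\beta_{n+1}.
\end{equation}
For $u\in\R^{3}$ write $[u]_{r}=\kappa(|u|/r)u$. Define vector fields along the block $c$ by
\begin{align*}
W_{0}&=a_{0}F_{I}(y')\otimes e_{0},\\
W_{i}&=\lambda\Bigl([y_{c}^{i-1}]_{\rho_{m}^{2}}-\beta_{n+1}(y')\bigl[y_{c}^{i-1}-a_{i-1}F_{I}(y')\bigr]_{\rho_{n+2}}\Bigr)\otimes e_{i},\qquad1\leq i\leq P.
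\end{align*}
The first term of $W_{i}$ is a shear. The second switches its derivative off near the intended trajectory. By \eqref{eq:F},
\begin{equation}\label{eq:W}
|W_{i}|\lesssim\rho_{m}^{2},\qquad\|D_{y'}W_{i}\|\lesssim\rho_{n+1}^{2},\qquad D_{y_{c}}W_{i}=\lambda\,U\otimes E_{i}\ \text{ with }\|U\|\leq10.
\end{equation}

By the choice of $\Lambda$ we have $(P+3)\ell_{q}\leq\frac{7}{60}L_{n}+(p+3)n<L_{n}/8$. So between the boundary of $I$ and its core there is room for $P+1$ nested boxes, the $i$-th having its faces at coordinates in $\ell_{q}(i/p+\Z)$. Smoothing their indicators, we obtain functions $\phi_{I,0},\ldots,\phi_{I,P}$ with values in $[0,1]$ and $C^{2}$ norm at most $C$, compactly supported in the interior of $I$, such that
\begin{itemize}
\item $\phi_{I,i}=1$ near $\supp\phi_{I,i+1}$, and $\phi_{I,P}=1$ near the closure of the core;
\item $d\phi_{I,i}$ is supported in $\mathcal{W}_{q,i}$.
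\end{itemize}
We make this choice $L_{n}\Z^{k}$-periodically. Put $\Xi=\zeta_{n+1}\chi_{m-3}\,\kappa(2|y_{c}|/\rho_{m})$. The amplifier applies the time-one maps of the fields $\phi_{I,i}(t)\,\Xi W_{i}$, in the order $i=0,\ldots,P$.

For any gate $\Gamma$ let $w_{\Gamma}=\Gamma_{*}\partial-\partial$. Where $\phi_{I,i}$ varies, the earlier functions equal $1$ and the later ones vanish. Since also $\partial\zeta_{n+1}=0$, for an amplifier we have
\begin{equation}\label{eq:w}
w_{\Gamma}=\sum_{i}(\partial\phi_{I,i})\,\Xi W_{i},
\end{equation}
with at most one non-zero term at each point.

\begin{lem}\label{lem:gate}
Let $\Gamma$ be a gate with span $[m,n]$.
\begin{enumerate}
\item[(a)] $\|D\Gamma^{\pm1}\|\leq\rho_{n+1}^{-15}$. Hence a product of distinct gates of levels at most $l$, and its inverse, have derivative at most $\rho_{l+2}^{-1}$.
\item[(b)] $w_{\Gamma}=\tilde{w}(b,\chi_{m-3}(y),y_{c},y')$, where $c$ is the block changed and $y'$ the coordinates read, if any. The function $\tilde{w}$ and its derivatives in the first two arguments are at most $\rho_{m}^{1/2}$. Its derivative in $y'$ is at most $\rho_{n+1}$ for an amplifier, and at most $\rho_{m}$ for an output gate.
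\item[(c)] Let $\mathcal{E}_{\Gamma}=\|N\,D_{y_{c}}\tilde{w}\,N^{-1}\|$, where $N$ is the frame of block $c$ resulting from the gates of lower level, and let $\mathcal{E}_{\Gamma}=0$ for an output gate. Then $\mathcal{E}_{\Gamma}\leq C2^{-q}$ for a frame gate introducing $N_{q}$, and $\mathcal{E}_{\Gamma}\leq C2^{-q}+\rho_{m}^{1/2}$ for an amplifier with frame $N_{q}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a frame gate, use $K_{q}\leq n=m$ and \eqref{eq:framecost}. For an output gate, $\|D\Gamma^{\pm1}\|\lesssim\rho_{m}^{-3}$, and $w_{\Gamma}$ is obtained from the displacement by replacing $\phi_{I}$ with $\partial\phi_{I}$. By \eqref{eq:span} the latter is $O(\rho_{m}^{10})$ in $C^{1}$, so $\|\tilde{w}\|_{C^{1}}\lesssim\rho_{m}^{7}$.

For an amplifier, $\|D\Xi\|\leq C/\rho_{m}$ by \eqref{eq:span}. So (b) and (c) follow from \eqref{eq:W}, \eqref{eq:w} and Lemma \ref{lem:frames}(b). The full derivative of $\phi_{I,i}\Xi W_{i}$ has the form $\lambda U\otimes E_{i}$, $\|U\|\leq10$, plus an error $\lesssim\rho_{m}$. Since $E_{i}^{2}=0$, variation of constants bounds the derivative of its flow, for times in $[-1,1]$, by $12\lambda\leq\lambda^{2}$. The product of these bounds is $\lambda^{2P+2}\leq\rho_{n+1}^{-15}$. The second assertion of (a) holds because $30\cdot2^{k+3}\leq M$.
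\end{proof}

\subsection{Analysis}

Let $\Gamma_{n}$ be the product of the gates of level $n$, in any fixed order, and let
\[
H_{n}=\Gamma_{1}\circ\cdots\circ\Gamma_{n}.
\]
Thus gates of higher level are applied first. We shall show that $(H_{n})_{*}\partial$ converges in $C^{1}$.

Say that a point is \emph{admissible} for a gate with span $[m,n]$ if $\zeta_{n+1}\chi_{m-3}=1$ near it and, when the gate acts on a block $c$, $|y_{c}|<4\rho_{n+3}$. Say that it is \emph{settled} if, in addition, each coordinate read by the gate is within $\rho_{n+3}$ of the relevant helix ($\gamma_{n+1}$ for an amplifier, $\gamma_{m}$ for an output gate). For an amplifier put
\[
v_{I}(t)=\phi_{I,0}(t)v_{0}+\sum_{i=1}^{P}\phi_{I,i}(t)(v_{i}-v_{i-1}).
\]
This has $C^{2}$ norm at most $C$, and its $e_{0}$-coefficient is $1$ on the core of $I$.

\begin{lem}\label{lem:amp}
At an admissible point, an amplifier sends $y_{c}$ to within $\rho_{n+2}$ of $F_{I}(y')\otimes v_{I}(t)$. Near a settled point it is given by
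\begin{equation}\label{eq:simple}
y_{c}\mapsto y_{c}+F_{I}(y')\otimes v_{I}(t),
\end{equation}
and consequently $\mathcal{E}_{\Gamma}$ vanishes at the image of that point.
\end{lem}

\begin{proof}
Suppose first that $y_{c}=0$. Inductively, if $i\geq1$ and $\phi_{I,i}(t)\neq0$, step $i$ starts at $F_{I}(y')\otimes v_{i-1}$. Throughout this step $y_{c}^{i-1}=a_{i-1}F_{I}(y')$ and $\Xi=1$, so $W_{i}=F_{I}(y')\otimes(v_{i}-v_{i-1})$, whatever the value of $\beta_{n+1}(y')$. The trajectory therefore ends at $F_{I}(y')\otimes v_{I}(t)$.

The bound in Lemma \ref{lem:gate}(a) was proved for all intermediate times as well. So the trajectory of an admissible point stays within $4\rho_{n+3}\rho_{n+1}^{-15}<\rho_{n+2}$ of this one. Along it $\Xi=1$ and both brackets in $W_{i}$ equal their arguments. Near a settled point $\beta_{n+1}(y')=1$, so the two occurrences of $y_{c}^{i-1}$ cancel, which gives \eqref{eq:simple}.
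\end{proof}

Let $\mathcal{O}_{i}=B_{i}\times\supp\chi_{i}\times\R^{k}$. Let $\mathcal{N}_{l}$ be the linear map which is the identity on the $b$ and $z$ directions, and acts on each block by the frame resulting from the gates of level at most $l$. Thus $\|\mathcal{N}_{l}^{\pm1}\|\leq l$.

\begin{lem}\label{lem:settled}
When $H_{i-1}$ is applied to a point $x\in\mathcal{O}_{i}$, every gate of level at most $i-4$ is applied at a settled point. At the point $\Gamma_{i-3}\Gamma_{i-2}\Gamma_{i-1}(x)$ we have
\[
DH_{i-4}=J\mathcal{N}_{i-4}\ \text{ with }\|J^{\pm1}\|\leq2,\qquad\|D^{2}H_{i-4}\|\leq\rho_{i-1}^{-1}.
\]
\end{lem}

\begin{proof}
Consider a gate with span $[m,n]$, $n\leq i-3$. We have $\zeta_{n+1}\chi_{m-3}=1$ near $x$, and by \eqref{eq:chi} this persists until the gate is applied. If it acts on block $c$, all gates of higher level on that block are supported in $|y_{c}|\leq\rho_{n+10}$. So the bound $|y_{c}|\leq\rho_{n+10}+2\rho_{i}$ holds at $x$, and also persists. The gate is therefore applied at an admissible point.

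Now let $n\leq i-4$. Each coordinate read by the gate was last changed by an amplifier of level $n+1$, at an admissible point, with $t$ in the core of that amplifier's cube. By Lemma \ref{lem:amp} it is within $\rho_{n+3}$ of the helix. This proves the first statement.

At a settled point an amplifier satisfies $\|D\Gamma-\mathrm{Id}\|\lesssim\rho_{m}$, by \eqref{eq:simple} and \eqref{eq:F}. So does an output gate, by \eqref{eq:flat} and \eqref{eq:span}. A frame gate is $y_{c}\mapsto N_{q-1}^{-1}N_{q}y_{c}$ near such a point, and its derivative in $b$ is $\lesssim\rho_{m}$. Thus in every case $D\Gamma=\mathcal{N}_{-}^{-1}(\mathrm{Id}+\epsilon_{\Gamma})\mathcal{N}_{+}$ with $\|\epsilon_{\Gamma}\|\lesssim\rho_{m}$, where $\mathcal{N}_{-}$ collects the frames resulting from the gates to the left of $\Gamma$ in the product, and $\mathcal{N}_{+}$ includes $\Gamma$ as well. The product telescopes, with $J=\prod(\mathrm{Id}+\epsilon_{\Gamma})$, and $\sum\|\epsilon_{\Gamma}\|$ is small for large $n_{0}$.

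The same formulas give $\|D^{2}\Gamma\|\leq\rho_{n+2}^{-1}$ at settled points. Products of consecutive gates in $H_{i-4}$ have derivative at most $2i^{2}$ at the points in question, so the chain rule gives $\|D^{2}H_{i-4}\|\leq i^{C}\rho_{i-2}^{-1}\leq\rho_{i-1}^{-1}$.
\end{proof}

For a gate $\Gamma$ let $H_{\Gamma}$ be the product of the gates to its left, and $Y_{\Gamma}=(H_{\Gamma})_{*}w_{\Gamma}$. Then
\[
(H_{n})_{*}\partial=\partial+\sum_{\Gamma\text{ of level}\leq n}Y_{\Gamma}.
\]
Put $\mathcal{U}_{i}=H_{i-1}(\mathcal{O}_{i})$. By \eqref{eq:chi} these sets decrease.

\begin{lem}\label{lem:transport}
If $\Gamma$ has span $[m,n]$, then $Y_{\Gamma}$ is supported in $\mathcal{U}_{m-3}$, and
\[
|Y_{\Gamma}|\leq\rho_{m}^{1/4},\qquad\|DY_{\Gamma}\|\leq4\,\mathcal{E}_{\Gamma}\circ H_{\Gamma}^{-1}+\rho_{m}^{1/4}.
\]
\end{lem}

\begin{proof}
Write $H_{\Gamma}=H_{m-7}\circ G$, where $G$ consists of gates with levels in $[m-6,n]$. We claim that
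\begin{equation}\label{eq:commute}
G_{*}w_{\Gamma}=w_{\Gamma}\circ G^{-1}.
\end{equation}
For an output gate this holds because all gates commute with translations of $z$. Suppose $\Gamma$ acts on block $c$. No gate in $G$ changes this block, by the spacing of spans. On $\supp w_{\Gamma}$ we have $|y_{c}|\leq\rho_{m}$. The cutoffs $\chi_{i}$ occurring in $G$ have $i\leq n$, so $r_{i,c}\geq\rho_{m}$, and they are locally independent of $y_{c}$ there. Finally, a gate in $G$ can read block $c$ only if $\Gamma$ is an amplifier and $t$ is in the core of one of its cubes. But $w_{\Gamma}$ vanishes near the closures of these cores. So $G$ locally commutes with translations of $y_{c}$ at the points of $\supp w_{\Gamma}$, proving \eqref{eq:commute}.

Next we differentiate $w_{\Gamma}\circ G^{-1}$, using Lemma \ref{lem:gate}(a),(b). The arguments $b$ and $y_{c}$ are unchanged by $G$. By \eqref{eq:chi},
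\[
\chi_{m-3}\circ G^{-1}=\chi_{m-3}\circ(\Gamma_{m-6}\Gamma_{m-5}\Gamma_{m-4})^{-1},
\]
and this has derivative at most $\rho_{m-1}^{-1}$. If $\Gamma$ is an amplifier, the gates in $G$ which change $y'$ have level at most $n-9$, so $y'\circ G^{-1}$ has derivative at most $\rho_{n-7}^{-1}$. If $\Gamma$ is an output gate, no gate in $G$ changes $y'$. Hence
\[
\|D(G_{*}w_{\Gamma})-(D_{y_{c}}\tilde{w})\circ G^{-1}\|\leq\rho_{m}^{1/3}.
\]

Since $\supp w_{\Gamma}\subseteq\mathcal{O}_{m-3}$, the field $w'=G_{*}w_{\Gamma}$ is supported in $\Gamma_{m-6}\Gamma_{m-5}\Gamma_{m-4}(\mathcal{O}_{m-3})$. This gives the claim about the support. It also lets us apply Lemma \ref{lem:settled}, with $i=m-3$, to $H=H_{m-7}$ in the identities
\[
Y_{\Gamma}\circ H=DH\,w',\qquad(DY_{\Gamma})\circ H=DH\,Dw'\,(DH)^{-1}+D^{2}H\bigl(w',(DH)^{-1}\cdot\bigr).
\]
The term $D_{y_{c}}\tilde{w}$ contributes at most $4\mathcal{E}_{\Gamma}$, since $\mathcal{N}_{m-7}$ acts on block $c$ by the frame in Lemma \ref{lem:gate}(c). Everything else is $\lesssim\rho_{m}^{1/3}$.
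\end{proof}

\begin{prop}\label{prop:conv}
The fields $(H_{n})_{*}\partial$ converge uniformly, together with their first derivatives.
\end{prop}

\begin{proof}
The numbers $\rho_{m}^{1/4}$ are summable over all gates. The bounds on $\mathcal{E}_{\Gamma}$ are summable over frame gates, since each $q$ occurs once on each block. For amplifiers we know only that $\sup\mathcal{E}_{\Gamma}\to0$, so we show that boundedly many of them contribute at any point $x$.

Consider an amplifier with span $[m,n]$. If $x\notin\mathcal{U}_{m-3}$, then $DY_{\Gamma}(x)=0$. If $x\in\mathcal{U}_{n+4}$, then by Lemma \ref{lem:settled}, $H_{\Gamma}^{-1}x$ is the image under $\Gamma$ of a settled point, so $\mathcal{E}_{\Gamma}(H_{\Gamma}^{-1}x)=0$ by Lemma \ref{lem:amp}. For amplifiers on the same block the sets $\mathcal{U}_{m-3}\setminus\mathcal{U}_{n+4}$ are disjoint. So at most one amplifier on each block contributes more than $\rho_{m}^{1/4}$ at $x$, and the tails of $\sum\|DY_{\Gamma}\|$ tend to zero uniformly.
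\end{proof}

\subsection{Completion of the construction}

The $k$ limit fields in Proposition \ref{prop:conv} are $C^{1}$, and they commute because their approximations do. They are independent of $z$, and equal the $\partial_{i}$ when $y$ is outside a bounded set. So we may replace $\mathbb{V}$ by a torus, and let $\mathbb{T}$ be its product with $B$. The fields generate a $C^{1}$ action of $\R^{k}$ on $\mathbb{T}\times\R^{k}$, of the form
\[
(x,z)\mapsto(\Phi^{t}x,\ z+\alpha(t,x)).
\]
Here $\alpha$ is a $C^{1}$ cocycle, and $\|\partial_{t}\alpha\|\leq C\sum_{\Gamma}\rho_{m}^{1/4}\leq1/2$.

Let $\omega$ be a configuration over $b\in\Sigma\subset B$. For an amplifier with span $[m,n]$, class $s$ and frame $N_{q}$, let $I$ be the cube of $b$ of level $n$ and class $s$ which contains the origin. Associate to the amplifier the vector
\[
\gamma_{m}(f_{I}(r_{I^{+}}))\otimes N_{q}v_{I}
\]
in its block, with $N_{q}$ and $v_{I}$ evaluated at $b$. Let $y(\omega)$ be the sum of these vectors over all amplifiers, which converges uniformly, and put $\iota(\omega)=(b,y(\omega))$.

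To prove \eqref{eq:hier}, take a large $l$ which is not special. For each class $s$ let $I_{s}$ be the cube of $b$ of level $l$ and class $s$ containing the origin. Let $y^{(l)}$ have $\gamma_{l}(r_{I_{s}})\otimes e_{0}$ in the block $(l\bmod20,s)$, and zero in the other blocks. Let $|t|<L_{l}/8$, so that every cube of level $l$ whose core contains $t$ is one of the $I_{s}$. Apply the gates of $H_{l-1}$ one by one to $(b+t,y^{(l)},0)$.

As in Lemma \ref{lem:settled}, each gate meets an admissible point, and a gate of level $n$ on block $c$ finds $|y_{c}|\leq\rho_{n+10}$. By downward induction on $n$, using \eqref{eq:simple}, each coordinate that it reads is within $\rho_{n+11}$ of the point of the helix which encodes the corresponding label of $S^{t}\omega$, or its image under $g_{j}$. So the point is settled. Since $f_{I}$ and $\bar{g}_{j}$ are constant near the symbols, the value read is exactly the correct one. The frame gates of lower level then multiply the vector written by each amplifier by its frame $N_{q}$. Therefore
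\[
H_{l-1}(b+t,y^{(l)},0)=\Bigl(b+t,\ y(S^{t}\omega)+o(1),\ \sum_{n_{j}<l}\psi_{j}(S^{t}\omega)\Bigr)\qquad(l\to\infty).
\]
As a function of $t$, the left side is an orbit of the fields $(H_{l-1})_{*}\partial_{i}$. Translate $z$ so that it vanishes at $t=0$, and let $l\to\infty$. This gives \eqref{eq:hier}.

Finally, stop the same computation after level $n$ and let $l\to\infty$. If the origin is in the core of a cube $I$ of level $n$, we find that the coordinate $y^{0}_{(n\bmod20,s(I))}$ of $H_{n-1}^{-1}(\iota(\omega),0)$ is within $\rho_{n+10}$ of $\gamma_{n}(r_{I})$. Distinct labels give points at least $\rho_{n}^{4}$ apart, so $\iota(\omega)$ determines $r_{I}$. By equivariance it determines every label. Thus $\iota$ is injective, and Theorem \ref{thm:hier} is proved.\qed

\section{Examples}

We prove the three parts of Theorem \ref{thm:examples}.

\subsection{An action with no $C^{2}$ model}

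Let $\sigma_{i}$, $i\geq1$, be Bernoulli shifts of entropy $2^{-i}$ on finite alphabets, and let $T^{u}=\prod_{i}\sigma_{i}^{u_{1}-iu_{2}}$. This action is free and ergodic. If $\mathcal{P}_{j}$ is the join of the first $j$ generators, the Shannon--McMillan--Breiman theorem gives $\hl(T,\mathcal{P}_{j})\leq\sum_{i}2(1+i)2^{-i}$. So $T$ has a differentiable model.

For a $C^{2}$ action of $\Z^{2}$ on a compact manifold with an ergodic invariant probability, the entropy $u\mapsto h_{\mu}(T^{u})$ is additive on each Weyl chamber, that is, on each component of the complement of the kernels of the finitely many non-zero Lyapunov functionals (Hu \cite{Hu}; see also \cite{BRW} and \cite[Theorem 1.1]{DQ}). For large $i$ the vectors $(2i-1,2)$ and $(2i+1,2)$ lie in the same chamber. But here $h_{\mu}(T^{u})=\sum_{i}2^{-i}|u_{1}-iu_{2}|$, which is strictly subadditive on this pair. This proves (a).

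\subsection{Zero slow entropy without a model}

Let $q_{1}=2$, $N_{j}=q_{j}^{2}$ and $q_{j+1}=j2^{N_{j}^{2}}q_{j}^{3}$. Divide $[0,q_{j+1})^{2}$ into \emph{large squares} of side $q_{j}^{3}$, and each of these into $N_{j}^{2}$ \emph{small squares} of side $q_{j}$. Let $E_{j}$ be the union of a fraction $1/j$ of the large squares. Choose $\varphi_{j}:\Z^{2}/q_{j+1}\Z^{2}\to\Z/2\Z$ which is constant on small squares, vanishes off $E_{j}$, and shows each of the $2^{N_{j}^{2}}$ possible patterns on equally many large squares of $E_{j}$. On $(\varprojlim\Z^{2}/q_{j}\Z^{2})\times\Z/2\Z$, with Haar measure, put
\[
T^{u}(x,s)=\Bigl(x+u,\ s+\sum_{j}(\varphi_{j}(x+u)-\varphi_{j}(x))\Bigr).
\]
Almost surely the sum has finitely many non-zero terms.

Fix $i$, and let $q_{j}\leq n<q_{j+1}$ with $j\geq i$. Outside the sites $u$ with $x+u\in E_{j}$, the $Q_{n}$-name of the partition $(x\bmod q_{i},s)$ is determined by $x\bmod q_{j}$ and one bit for each of the at most $9$ squares of side $q_{j+1}$ which are met. The excluded sites have expected density $1/j$. So for each $\varepsilon>0$ and large $n$, $2^{9}n^{2}$ Hamming balls of radius $\varepsilon$ cover measure $1-\varepsilon$. By approximation the same holds for every finite partition.

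Suppose that $\hl(T)<\infty$. Then there is a $\Z/2\Z$-valued function $s'$, with $\mu(s'\neq s)<10^{-3}$, whose partition has finite linear entropy. Let $n=q_{j}^{3}$. Almost surely, for large $j$, the $s'$-name on $Q_{n}$ belongs to a fixed list of $e^{Cn}$ names. By the ergodic theorem, as each ergodic component has mass at least $1/2$, it differs from the $s$-name in at most $n^{2}/100$ sites. On the large square containing the origin, the $s$-name is the sum of a fixed pattern, a constant and $\varphi_{j}$. A majority vote in each small square therefore recovers the pattern of $\varphi_{j}$ from the $s'$-name, up to a constant and $N_{j}^{2}/50$ errors. So this pattern lies in a fixed set of size at most $2n^{2}e^{Cn}2^{N_{j}^{2}/2}$.

Since $N_{j}^{2}=n^{4/3}$, the probability that $x\in E_{j}$ and its pattern lies in this set is summable in $j$. Hence a.e. $x$ lies in only finitely many $E_{j}$. This is impossible, because these events are independent and have probability $1/j$. Thus $\hl(T)=\infty$. The action is ergodic, since otherwise it would consist of two copies of the odometer, whose linear entropy is $0$. This proves (b).

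\subsection{Maximal slow entropy with a model}

We recall from \cite{Ho} what is needed about $\rho_{slow}$. For a set $A$ of finite positive measure let $R_{n}(x)=\{u\in Q_{n}:T^{u}x\in A\}$ and $d_{n}(x,y)=|R_{n}(x)\triangle R_{n}(y)|/|R_{n}(x)\cup R_{n}(y)|$. If $N(n,\varepsilon)$ sets of $d_{n}$-diameter at most $\varepsilon$ are needed to cover a fraction $1-\varepsilon$ of $A$, then
\[
\limsup_{n\to\infty}\frac{\log\log N(n,\varepsilon)}{\log n}\leq\rho_{slow}\leq2.
\]

Let $q_{1}=4$ and $N_{j}=q_{j}^{j}$. Choose a large multiple $q_{j+1}$ of $4q_{j}$ and a set $C_{j}\subseteq q_{j}\Z^{2}\cap[q_{j+1}/4,q_{j+1}/2)^{2}$ consisting of one translate of $q_{j}S$ for each non-empty $S\subseteq\{1,\ldots,N_{j}\}^{2}$, these translates being more than $3q_{j}N_{j}$ apart. In the odometer $\varprojlim\Z^{2}/q_{j}\Z^{2}$ let $A=\{\sum c_{j}:c_{j}\in C_{j}\}$, with the $c_{j}$ independent and uniform. Two points of $A$ lie in the same orbit exactly when their digits $c_{j}$ eventually agree. So this measure extends to an ergodic invariant $\sigma$-finite measure on the union of the translates of $A$. It is infinite, because $A$ is Haar null and the odometer is uniquely ergodic. The partitions into residues modulo $q_{j}$ show that $\hl=0$, so there is a differentiable model.

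Let $n=q_{j}(N_{j}+1)$ and $F=C_{1}+\cdots+C_{j-1}$. For $x\in A$ we have $R_{n}(x)=q_{j}(S-s)+F-f$, where $(S,s,f)$ is uniformly distributed among the triples with $s\in S$ and $f\in F$. Points with the same $(s,f)$ are at distance at least $|S\triangle S'|/N_{j}^{2}$. So a set of diameter $1/50$ accounts for at most $n^{2}2^{N_{j}^{2}/2}$ triples, out of at least $2^{N_{j}^{2}}-1$. Hence $N(n,1/50)\geq2^{N_{j}^{2}/3}$ for large $j$. Since $N_{j}=n^{1-o(1)}$, we get $\rho_{slow}=2$. This proves (c).

\end{document}
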